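\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\kappa}
\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\ind}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Phase transition for the fractional Edwards polymer measure}
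\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Edwards model of a self-repelling polymer in $\R^d$ built on fractional Brownian motion with Hurst index $H$. Outside the Brownian case, the polymer measure was known to exist only for $Hd\le 1$. We settle the construction problem in the whole subcritical range $Hd<2$, for every coupling constant. If $H<\frac3{d+2}$, the regularized measures converge. Their limit is equivalent to the law of fractional Brownian motion when $Hd<\frac32$, and singular with respect to it when $Hd\ge\frac32$. If $H\ge\frac3{d+2}$, no subsequence converges. The proof combines the Bou\'e-Dupuis variational formula with an induction over time scales, and it does not use the Markov property.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

The subject of this paper is the fractional Edwards measure, given by the formal expression
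\begin{equation}\label{formal}
d\rho(X)=Z^{-1}\exp\Big(-g\iint_{0<s<t<1}\delta(X_t-X_s)\,ds\,dt\Big)\,d\mu(X).
\end{equation}
Here $g>0$, and $\mu$ is the law of fractional Brownian motion in $\R^d$, $d\ge2$, with Hurst index $H\in(0,1)$. Its coordinates are independent and have increments of variance $|t-s|^{2H}$. On a time interval of length $\tau$, the interaction has size $g\tau^{2-Hd}$. The model is therefore subcritical when $Hd<2$, and the problem is to give a meaning to \eqref{formal} in this range.

We begin with the history of the problem. Edwards \cite{Ed} introduced \eqref{formal} for $H=\frac12$. In the plane, Varadhan \cite{Va} constructed the measure by subtracting the infinite mean of the self-intersection local time. In three dimensions, the measure is singular with respect to Wiener measure. It was constructed by Westwater \cite{We1,We3}, and later by Bolthausen \cite{Bo} with a simpler method; see also \cite{BFF}. These three-dimensional constructions rely on the independence of Brownian increments.

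For general $H$, the interaction itself is well understood. Following Rosen \cite{Ro}, Hu and Nualart \cite{HN} showed that the centered self-intersection local time exists in $L^2$ for $Hd<\frac32$. Beyond this threshold, its regularizations obey limit theorems after division by a diverging factor \cite{HN,JN}. Much less is known about the measure. Grothaus, Oliveira, da Silva, and Streit \cite{GOSS} constructed it for $Hd<1$, and extended Varadhan's argument to $Hd=1$ for small $g$. See \cite{BFS} for its stochastic quantization, and \cite{HNS} for stretched exponential moments of the interaction. To our knowledge, the measure has not been constructed for any $H\neq\frac12$ with $Hd>1$.

Our main result treats all subcritical parameters. We first give it informally; Theorem~\ref{THM:main} is the precise version.

\begin{theorem}\label{THM:0}
Let $Hd<2$ and $g>0$.
\begin{itemize}
\item[(i)] If $H<\frac3{d+2}$, the measure \eqref{formal} exists. It is equivalent to $\mu$ for $Hd<\frac32$ and singular with respect to $\mu$ for $Hd\ge\frac32$.
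\item[(ii)] If $H\ge\frac3{d+2}$, the regularized measures have no weak limit along any subsequence.
\end{itemize}
\end{theorem}

In dimension three, for example, the measure is equivalent to $\mu$ for $H<\frac12$ and singular for $\frac12\le H<\frac35$, while it does not exist for $H\ge\frac35$. In each dimension $d\ge4$, it exists for all $H<\frac2d$. For $d=3$ and $H=\frac12$, we obtain a new proof of the existence of the three-dimensional polymer measure.

\begin{remark}
The number $\frac3{d+2}$ is Flory's approximation to the end-to-end exponent of a polymer. Here it is an exact threshold, for a reason that concerns short times. To first order in $g$, adding a small velocity $v$ to the path lowers the interaction energy by a multiple of $g|v|^2\int_0^1u^{2-H(d+2)}du$. This integral diverges exactly when $H\ge\frac3{d+2}$.
\end{remark}

\subsection{Construction of the measure}

For $\eps>0$, let $\delta_\eps(x)=(2\pi\eps^2)^{-\frac d2}e^{-|x|^2/2\eps^2}$. We define
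\[
V_\eps(X)=\iint_{0<s<t<1}\delta_\eps(X_t-X_s)\,ds\,dt,
\qquad
d\rho_\eps=Z_\eps^{-1}e^{-gV_\eps}d\mu,
\]
where $Z_\eps$ makes $\rho_\eps$ a probability measure. For $Hd<\frac32$, we write $\overline V$ for the $L^2(\mu)$-limit of $V_\eps-\E V_\eps$, which exists by \cite[Theorem 1]{HN}.

\begin{theorem}\label{THM:main}
Let $d\ge2$, $0<H<1$, and $g>0$.
\begin{itemize}
\item[(i)] Suppose that $Hd<2$ and $H<\frac3{d+2}$. As $\eps\to0$, the measures $\rho_\eps$ converge weakly on $C([0,1];\R^d)$ to a probability measure $\rho$. Under $\rho$, the path is H\"older continuous of every order less than $H$.
\begin{itemize}
\item[(a)] If $Hd<\frac32$, then
\begin{equation}\label{unif}
\sup_{\eps>0}\E\big[e^{-g(V_\eps-\E V_\eps)}\big]<\infty,
\end{equation}
the convergence holds in total variation, and $d\rho=Z^{-1}e^{-g\overline V}d\mu$.
\item[(b)] If $Hd\ge\frac32$, then $\rho$ and $\mu$ are mutually singular.
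\end{itemize}
\item[(ii)] Suppose that $H>\frac12$ and $H\ge\frac3{d+2}$. Then $\rho_\eps(\|X\|_{L^2(0,1)}\le K)\to0$ for every $K>0$. In particular, $\rho_\eps$ has no weak limit along any sequence $\eps\to0$, even on $L^2((0,1);\R^d)$.
\end{itemize}
\end{theorem}

When $Hd<2$, the inequality $H\ge\frac3{d+2}$ forces $H>\frac12$. Thus the two parts cover the whole subcritical range.

Our plan comes from the work of Oh, Okamoto, and Tolomeo \cite{OOT} on the $\Phi^3_3$-measure, which builds on the variational method of Barashkov and Gubinelli \cite{BG}. We take three ideas from \cite{OOT}. The Bou\'e-Dupuis formula is used to control partition functions even though the densities do not converge. Singularity is detected by an exponential moment of a statistic that is negligible under the Gaussian measure. Non-convergence is proved by taming the partition function and exhibiting a coherent drift whose gain in energy exceeds its cost. The drift in \cite{OOT} is a concentrated bump, whereas ours is a fast straight line.

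In \cite{OOT}, one change of the drift removes the divergence. This is not available here. The interaction is not a polynomial, and more and more orders of perturbation theory diverge as $Hd\uparrow2$. We therefore apply the variational formula one scale at a time, through the decoupling inequality of Lemma~\ref{LEM:dec}.

We write $X$ as a superposition of compactly supported pulses and cut time into $M$ blocks. Given the pulses that do not fit inside a block, the blocks are independent. Each block has a conditional partition function, which is an even function of these remaining pulses. Averaging the $M$ functions amplifies their total fluctuation by at most $M^{\max(2H-1,0)}\log M$, while the coupling of a block is smaller by the factor $M^{-(2-Hd)}$. The second effect wins exactly under the hypotheses of Theorem~\ref{THM:main}\,(i). The interaction between different blocks is controlled by its sign and by a Gaussian direction that translates one block rigidly.

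Several ingredients have earlier sources. The splitting of the interaction into blocks goes back to \cite{Va,We1}, and its sign is used inductively in \cite{BFF,Bo}. Pulse representations of fractional Brownian motion appear in \cite{CM}. Working with a large block factor is a standard device of the renormalization group.

\begin{remark}
We do not treat the case $H\le\frac12$, $Hd\ge2$. We also do not decide whether a path-dependent counterterm restores convergence in the regime of Theorem~\ref{THM:main}\,(ii).
\end{remark}

\section{Notations and basic lemmas}

We set
\[
\kk=2-Hd,\qquad \beta=\max(2H-1,0).
\]
The hypotheses of Theorem~\ref{THM:main}\,(i) are equivalent to $\kk>\beta$.

The symbol $\|\cdot\|_p$ denotes the norm of $L^p(\Omega,\PP)$, while $\|\cdot\|_{L^p}$ is a Lebesgue norm. For functions $f(x)$ and $q(x,y)$ with $x,y\in\R^d$, we write
\[
|f|_*=\|f\|_{L^1}+\|f\|_{L^2},\qquad q^\flat(x)=\|q(x,\cdot)\|_{L^2}.
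\]
The pairing of a function and a measure is $\ip\cdot\cdot$. The occupation measure of a path $h$ is $\ell=\ell(h)$, so that $\ip{\Ld}{\ell}=\int_0^1\Ld(h_t)\,dt$.

\subsection{Tools from stochastic analysis}

Let $X$ be a centered Gaussian element of a separable Banach space, with Cameron-Martin space $\HH$. We realize $X$ as the value at time one of a Brownian motion in this space. A drift is an $\HH$-valued process $\theta$ that is progressively measurable for this Brownian motion and square integrable. We put $I(\theta)=\int_0^1\theta(s)\,ds$.

\begin{lemma}[Bou\'e-Dupuis formula \cite{BD,Zh}]\label{LEM:BD}
For every bounded measurable function $F$,
\[
-\log\E\big[e^{-F(X)}\big]=\inf_\theta\E\Big[F(X+I(\theta))+\frac12\int_0^1\|\theta(s)\|_\HH^2\,ds\Big].
\]
\end{lemma}

The next lemma is a Gaussian Brascamp-Lieb inequality; see \cite{CDP}. The variational proof is Lehec's \cite{Le}.

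\begin{lemma}\label{LEM:dec}
Let $G_1,\dots,G_M$ be centered, jointly Gaussian processes, and let $P\ge1$. Suppose that $\Var(\sum_j\eta_j)\le P\sum_j\Var\eta_j$ whenever each $\eta_j$ is a linear functional of $G_j$. Then, for $p\ge1$,
\[
\Big\|\prod_jF_j(G_j)\Big\|_p\le\prod_j\|F_j(G_j)\|_{Pp}.
\]
\end{lemma}

\begin{proof}
We may take $p=1$ and $F_j\ge0$. By truncation and martingale approximation, we may also assume that $\log F_j$ is bounded and that $G_j=T_j\zeta$, where $\zeta$ is a standard Gaussian vector and $T_jT_j^*=\mathrm{Id}$. By duality, the hypothesis becomes $\sum_j|T_jx|^2\le P|x|^2$. For a drift $\theta$, set $\theta_j=T_j^*T_j\theta$. Then
\begin{align*}
\E\Big[\sum_j\log F_j\big(T_j(\zeta+I(\theta))\big)-\frac12\int_0^1|\theta|^2\Big]
&\le\frac1P\sum_j\E\Big[P\log F_j\big(T_j(\zeta+I(\theta_j))\big)-\frac12\int_0^1|\theta_j|^2\Big]\\
&\le\frac1P\sum_j\log\E\big[F_j(G_j)^P\big]
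\end{align*}
by Lemma~\ref{LEM:BD}. Take the supremum over $\theta$ and use Lemma~\ref{LEM:BD} again.
\end{proof}

\begin{lemma}\label{LEM:even}
Let $G$ be a centered Gaussian process, and let $\F$ be generated by centered variables that are jointly Gaussian with $G$. Suppose that $0<\varrho\le1$ and that $\Var\E[\eta|\F]\le\varrho^2\Var\eta$ for all linear functionals $\eta$ of $G$. Let $w$ be an even function of $G$ with mean zero, such that $\|w\|_r\le Ar$ for $2\le r\le p$. Then
\[
\|\E[w|\F]\|_p\le2\varrho^2Ap.
\]
\end{lemma}

\begin{proof}
The conditional expectation is the second quantization $\Gamma(T)$ of an operator with $\|T\|\le\varrho$. Nelson's theorem states that $\Gamma(T)$ is a contraction from $L^r$ to $L^p$ if $\|T\|^2\le\frac{r-1}{p-1}\le1$; see \cite[Chapters 4 and 5]{Ja}.

If $\varrho^2p\ge1$, use $r=\max(2,1+\varrho^2(p-1))\le\min(p,2\varrho^2p)$. If $\varrho^2p<1$, write $\Gamma(T)=\Gamma(p^{-\frac12})\Gamma(p^{\frac12}T)$. The first factor is a contraction from $L^2$ to $L^p$. Since $w$ has no chaos component of order zero or one, $\|\Gamma(p^{\frac12}T)w\|_2\le p\varrho^2\|w\|_2$.
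\end{proof}

\subsection{A decomposition of fractional Brownian motion}\label{SUBSEC:pulse}

Let $\xi$ be an $\R^d$-valued white noise on $\R\times(0,\infty)$. To a point $(u,r)$ we attach the pulse
\[
\phi_{u,r}(t)=c_Hr^{H-1}\phi\Big(\frac{t-u}r\Big),\qquad\phi(x)=\max(\min(x,1-x),0),
\]
which is supported in $[u,u+r]$. Since $\int|\phi(x+y)-\phi(y)|^2dy\le C\min(x^2,1)$, the process
\[
X_t=\int\big(\phi_{u,r}(t)-\phi_{u,r}(0)\big)\,\xi(du,dr)
\]
is well defined. It is $H$-self-similar with stationary increments, so it has law $\mu$ for a suitable $c_H$.

For an interval $J\subset[0,1]$, let $Y^J$ be the part of $X$ that comes from the pulses supported in $J$. Let $\F_J$ be generated by the noise of all other pulses. Then $Y^J$ vanishes outside the interior of $J$ and is independent of $\F_J$, while $X-Y^J$ is $\F_J$-measurable. For $J=[0,1]$ we write $Y$, $\F$, and $B=X-Y$.

Given an integer $M\ge2$, put $\tau=1/M$ and cut $[0,1]$ into the blocks $I_j=[(j-1)\tau,j\tau]$. Let $\ell_j$ be the occupation measure of $X$ during $I_j$. Let $\G\supset\F$ be generated by the noise of the pulses that are not supported in a single block, and put $R=X-\sum_jY^{I_j}$. The processes $Y^{I_j}$ are independent of each other and of $\G$. The process $R$ is $\G$-measurable, and $X=Y^{I_j}+R$ on $I_j$. By scaling,
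\[
\big(\tau^{-H}Y^{I_j}_{(j-1+t)\tau}\big)_{t\in[0,1]}
\quad\text{and}\quad
B_j=\big(\tau^{-H}(R_{(j-1+t)\tau}-R_{(j-1)\tau})\big)_{t\in[0,1]}
\]
are jointly distributed as $Y$ and $B$. We write $j^*=\min(j,M+1-j)$. Then $d_j=(j^*-1)\tau$ is the distance from $I_j$ to $\{0,1\}$.

\begin{lemma}\label{LEM:cor}
There is $C_1=C_1(H)$ such that the following holds with $P=P(M)=C_1M^\beta\log M\ge2$. If each $\eta_j$ is a linear functional of $B_j$, then
\[
\Var\Big(\sum_j\eta_j\Big)\le P\sum_j\Var\eta_j,
\qquad
\Var\E[\eta_j|\F]\le\varrho_j^2\Var\eta_j,
\]
where $0<\varrho_j\le1$ and $\sum_j\varrho_j^2\le P$.
\end{lemma}

\begin{proof}
It suffices to treat one coordinate and $\eta_j=\sum_kc_kR_{t_k}$, with $t_k\in I_j$ and $\sum_kc_k=0$. Put
\[
\eta_j(u,r)=\sum_kc_k\phi_{u,r}(t_k),\qquad \sigma_j(r)=\int\eta_j(u,r)^2du.
\]
All pulses with $r>\tau$ contribute to $R$, so $\Var\eta_j\ge\int_\tau^\infty\sigma_j$.

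The function $Q(x)=\sum_kc_k(t_k-x)_+$ vanishes to the right of $I_j$ and equals a constant $Q_-$ to its left. Moreover,
\[
\eta_j(u,r)=c_Hr^{H-2}\big(Q(u)-2Q(u+\tfrac r2)+Q(u+r)\big).
\]
For $r\ge4\tau$, it follows that
\[
\sigma_j(r)\asymp r^{2H-4}\big(\|Q\|_{L^2(I_j)}^2+rQ_-^2\big).
\]
For the upper bound, note that $\eta_j(u,r)=0$ unless $[u,u+r]$ meets $I_j$. For the lower bound, keep only $u\in I_j$ and those $u$ for which $I_j\subset[u,u+\frac r2]$. Comparing with $\int_{4\tau}^{8\tau}\sigma_j$, we obtain
\begin{equation}\label{tail}
\int_{r_0}^\infty\sigma_j(r)\,dr\le C(r_0/\tau)^{2H-2}\Var\eta_j,\qquad r_0\ge\tau.
\end{equation}

A pulse with $r\le\tau$ is nonzero on at most two blocks. A pulse with $2^k\tau<r\le2^{k+1}\tau$ is nonzero on at most $C\min(2^k,M)$ blocks. By the Cauchy-Schwarz inequality and \eqref{tail}, the first claim holds with the constant
\[
2+C\sum_{k\ge0}\min(2^k,M)2^{k(2H-2)}\le CM^\beta\log M.
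\]
A pulse that meets $I_j$ and is not supported in $[0,1]$ has $r\ge d_j$. Thus \eqref{tail} gives the second claim with $\varrho_j^2=\min(1,C(j^*)^{2H-2})$.
\end{proof}

Let $f(h;x)\ge0$ depend on a path $h$ and a point $x\in\R^d$. Its \emph{copy on the block} $I_j$ is
\[
f_j(x)=\tau^{1-Hd}f\big(B_j;\tau^{-H}(x-R_{(j-1)\tau})\big).
\]
This is the scaling of an occupation density, and
\[
\|f_j\|_{L^1}=\tau\|f(B_j)\|_{L^1},\qquad\|f_j\|_{L^2}=\tau^{\frac\kk2}\|f(B_j)\|_{L^2}.
\]
The copy $q_j$ of a function $q(h;x,y)$ is defined by rescaling both variables in this way, with the prefactor $\tau^{2-2Hd}$. Then $(q_j)^\flat$ is $\tau^{\kk/2}$ times the copy of $q^\flat$. The copy of a scalar function $z(h)$ is $z_j=z(B_j)$.

The next lemma says that averaging turns an $L^1$ bound into an $L^2$ bound, except on four blocks.

\begin{lemma}\label{LEM:avg}
Let $\kk>0$ and $p\ge2$, and let $\Pi_j\ge0$ be $\G$-measurable. Then, with $C$ independent of $M$ and $p$,
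\[
\Big\|\,\Big|\sum_j\E[f_j\Pi_j|\F]\Big|_*\Big\|_p
\le C\max_j\big\|\Pi_j\|f(B_j)\|_{L^1}\big\|_p
+4\tau^{\frac\kk2}\max_j\big\|\Pi_j\|f(B_j)\|_{L^2}\big\|_p.
\]
\end{lemma}

\begin{proof}
Minkowski's inequality handles the $L^1$ norms. It also handles the $L^2$ norms for the blocks with $j^*\le2$, of which there are at most four.

For $j^*\ge3$, let
\[
A=\{(u,r):\ d_j/2<r<d_j,\ [u,u+r]\cap I_j\ne\emptyset\},\qquad\zeta=|A|^{-\frac12}\xi(A).
\]
These pulses are supported in $[0,1]$ and are longer than a block. Hence $\zeta$ is a $\G$-measurable standard Gaussian vector, independent of $\F$. Let $\G'\supset\F$ be generated by the Gaussian variables of $\G$ that are orthogonal to $\zeta$. For $t\in I_j$, the coefficient of $\zeta$ in $R_t$ is
\[
e=|A|^{-\frac12}\int_A\phi_{u,r}(t)\,du\,dr=\frac{c_H}4|A|^{-\frac12}\int_{d_j/2}^{d_j}r^H\,dr\asymp d_j^H,
\]
which does not depend on $t$. Therefore $B_j$ is $\G'$-measurable, and $f_j=f_j^\circ(\cdot-e\zeta)$ for a $\G'$-measurable function $f_j^\circ$.

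Regard $\Pi_j$ as a function of $e\zeta$, with the other variables frozen. Then $\E[f_j\Pi_j|\G']=f_j^\circ*(\Pi_j\delta_e)$. Young's inequality gives
\[
\|\E[f_j\Pi_j|\G']\|_{L^2}\le C\tau d_j^{-\frac{Hd}2}\,\E\big[\Pi_j^2\|f(B_j)\|_{L^1}^2\,\big|\,\G'\big]^{\frac12}.
\]
We conclude by Jensen's inequality, since $\sum_{j^*\ge3}\tau d_j^{-Hd/2}\le C$ for $Hd<2$.
\end{proof}

\begin{lemma}\label{LEM:gauss}
Let $\kk>0$. For every path $h$, the measures $\E[\ell(Y+h)]$ and $\E[\ell(Y+h)^{\otimes2}]$ have densities $m^0$ and $q^0$. They satisfy $|m^0|_*+|(q^0)^\flat|_*\le C$, uniformly in $h$.
\end{lemma}

\begin{proof}
If $r=\min(|t-s|,t,1-t)$, then $Y^{[t-r,t+r]}_t$ is independent of $Y_s$ and of the remaining part of $Y_t$. Hence each coordinate of $Y_t$ has conditional variance at least $cr^{2H}$ given $Y_s$. Similarly, its variance is at least $c\min(t,1-t)^{2H}$. Since $\|\delta_e\|_{L^2}=Ce^{-d/2}$, we find
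\[
\|m^0\|_{L^2}\le C\int_0^1\min(t,1-t)^{-\frac{Hd}2}dt,\qquad
(q^0)^\flat\le Cm^0\sup_s\int_0^1\min(|t-s|,t,1-t)^{-\frac{Hd}2}dt.
\]
Both integrals are bounded, and $\|m^0\|_{L^1}=1$.
\end{proof}

\section{Construction of the measure below the Flory exponent}\label{SEC:con}

In this section we assume $\kk>\beta$ and prove Theorem~\ref{THM:main}\,(i). Subsection~\ref{SUBSEC:models} states two estimates at small coupling. We deduce the theorem from them in Subsections~\ref{SUBSEC:tight}--\ref{SUBSEC:sing}, and prove them in Subsections~\ref{SUBSEC:pf1} and~\ref{SUBSEC:pf2}.

Fix $\alpha\in(\beta/\kk,1)$. Choose $M$ so large that
\begin{equation}\label{M}
P\le M^{\alpha\kk},\qquad C_0P\le M^\kk,\qquad C_0\le M^{\frac\kk2},
\end{equation}
where $C_0=C_0(H,d)$ is a large constant. In the two inductions below, constants $C$ are independent of $M$, while constants $C_M$ may depend on it. No constant depends on $\eps$.

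\subsection{Block models}\label{SUBSEC:models}

Let $\D_k$ be the partition of $[0,1]$ into $M^k$ equal intervals. For $J=[t_0,t_1]\in\D_k$, let $J_1,\dots,J_M$ be its subintervals in $\D_{k+1}$. Define
\[
W_J=\sum_{i<j}\iint_{J_i\times J_j}\delta_\eps(X_t-X_s)\,ds\,dt,
\qquad
\psi_J=\cos\big(|J|^{-H}(X^{(1)}_{t_1}-X^{(1)}_{t_0})\big)-e^{-\frac12},
\]
where $X^{(1)}$ is the first coordinate. We drop the subscript when $J=[0,1]$. Note that $\E\psi_J=0$ and that $\psi$ is $\F$-measurable. The partial sums
\[
V^N_\eps=\sum_{k<N}\sum_{J\in\D_k}W_J
\]
converge to $V_\eps$ as $N\to\infty$, uniformly in the path, for each fixed $\eps$.

\begin{lemma}\label{LEM:W}
We have $\sup_\eps\E W^2\le C_M$. For fixed $N$, the map $\eps\mapsto V^N_\eps\in L^2(\Omega)$ extends continuously to $\eps=0$.
\end{lemma}

\begin{proof}
For $i\ne j$, Lemma~\ref{LEM:gauss} gives
\[
\E\big[\ip{\delta_\eps*\ell_i}{\ell_j}^2\,\big|\,\G\big]=\ip{\delta_\eps^{\otimes2}*q^0_i}{q^0_j}\le\|q_i^0\|_{L^2}\|q_j^0\|_{L^2}\le C.
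\]
This proves the first claim. By scaling, $V^N_\eps$ is bounded in $L^2(\Omega)$.

Next, $\E[V^N_\eps V^N_{\eps'}]$ is an integral of $(2\pi)^{-d}\det(\Sigma+\mathrm{diag}(\eps^2,\eps'^2))^{-d/2}$, where $\Sigma$ is the covariance matrix of two increments of $X^{(1)}$. It increases to a finite limit as $\eps,\eps'\downarrow0$. This gives the second claim.
\end{proof}

A \emph{model} with coupling $g$ and depth $N\ge0$ is a functional of the form
\begin{equation}\label{model}
U=g\sum_{k<N}\sum_{J\in\D_k}\big(a_kW_J+b_k|J|^\kk\psi_J\big),\qquad0\le a_k\le1,\quad|b_k|\le1.
\end{equation}
The main example is $U=gV^N_\eps$; the terms $\psi_J$ serve only to prove singularity. Each model is bounded, even, and depends only on the increments of the path. We write $U^n$ for the truncation of $U$ to the levels $k<n$.

By scaling,
\[
U=g(a_0W+b_0\psi)+\sum_jU_j,
\]
where $U_j$ is a model $U'$ evaluated on the rescaled increments of $X$ in $I_j$. We call $U'$ the \emph{child} of $U$. It has depth $N-1$, coupling $g'=gM^{-\kk}$, regularization parameter $\eps M^H$, and coefficients $(a_{k+1},b_{k+1})$. The zero model is its own child, with $a_0=b_0=0$.

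Put $\om=e^{-U}/\E e^{-U}$ and $\om_j=e^{-U_j}/\E e^{-U_j}$. Then
\begin{equation}\label{rec}
\ld\,\om=\chi\, e^{-ga_0W}\prod_j\om_j,\qquad\text{where}\quad
\chi=e^{-gb_0\psi},\quad\ld=\ld(U)=\frac{\E e^{-U}}{(\E e^{-U'})^M}.
\end{equation}

For a path $h$, let $\E_h$ denote expectation with $X=Y+h$. Thus $\E[\,\cdot\,|\F]=\E_B$ on functions of the path. Define
\[
z(h)=\E_h[\om],\qquad m(h)=\E_h[\om\,\ell],\qquad q(h)=\E_h[\om\,\ell\otimes\ell].
\]
The last two measures have densities by Lemma~\ref{LEM:gauss}. The function $z$ is even, $\E z(B)=1$, and $\|m\|_{L^1}=z$. Inside $\|\cdot\|_p$, these functions are evaluated at $h=B$.

From now on, $z_j,m_j,q_j$ denote the copies on $I_j$ of the functions belonging to the \emph{child}. They are the conditional expectations of $\om_j$, $\om_j\ell_j$, and $\om_j\ell_j\otimes\ell_j$ given $\G$.

\begin{proposition}\label{PROP:1}
There are constants $g_*,A_0,A_1,A_2>0$ such that every model with coupling $g\le g_*$ satisfies $|\ld-1|\le C_Mg$ and
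\[
\|z-1\|_p\le A_0gp,\qquad\||m|_*\|_p\le A_1,\qquad\||q^\flat|_*\|_p\le A_2
\qquad\text{for } 2\le p\le g^{-\alpha}.
\]
\end{proposition}

We record a consequence that uses Proposition~\ref{PROP:1} only for the child. If $2\le p\le g^{-\alpha}$, then $Pp\le(g')^{-\alpha}$ and $Pg'\le g$ by \eqref{M}. Hence $\|z_j-1\|_{Pp}\le A_0gp$. For any set $S$ of blocks, Lemmas~\ref{LEM:dec} and~\ref{LEM:cor} then give
\begin{equation}\label{prod}
\Big\|\prod_{j\in S}F_j(B_j)\prod_{i\notin S}z_i\Big\|_p\le e^{MA_0gp}\prod_{j\in S}\|F_j(B_j)\|_{Pp}.
\end{equation}
We take $g_*$ so small that $g_*^{-\alpha}\ge2$ and $e^{MA_0g_*^{1-\alpha}}\le2$.

The second estimate measures the effect of the last level. Let $C_b^+$ be the set of bounded, continuous, nonnegative functions on $\R^d$.

\begin{proposition}\label{PROP:2}
The following holds if $g_*$ is small enough. Let $U$ be a model with coupling $g\le g_*$ and depth $N+1$. Mark the objects belonging to $\tilde U=U^N$ with a tilde, and put $\hat z=z-\tilde z$. There are nonnegative functions $\hat m(h;x)$ and $\hat q(h;x,y)$ such that
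\begin{equation}\label{maj}
\Big|\E_h\Big[(\om-\tilde\om)\,e^{-\ip{\Ld'}{\ell}}\big(1-e^{-\ip\Ld\ell}\big)\Big]\Big|
\le\ip\Ld{\hat m(h)}+\ip{\Ld\otimes\Ld'}{\hat q(h)}
\end{equation}
for all paths $h$ and all $\Ld,\Ld'\in C_b^+$, and such that
\[
\|\hat z\|_p+\||\hat m|_*\|_p+\||\hat q^\flat|_*\|_p\le C_M2^{-N}gp,\qquad2\le p\le g^{-\alpha}.
\]
If $N\ge1$, then also $|\ld-\tilde\ld|\le C_M2^{-N}g^2$.
\end{proposition}

Taking $\Ld'=0$ in \eqref{maj}, we get
\begin{equation}\label{maj2}
\Big|\E_h\big[(\om-\tilde\om)e^{-\ip\Ld\ell}\big]-\hat z(h)\Big|\le\ip\Ld{\hat m(h)}.
\end{equation}

\begin{corollary}\label{COR:ld}
For every model with coupling $g\le g_*$ and every $N_0\ge1$,
\[
|\log\ld(U)-\log\ld(U^{N_0})|\le C_M2^{-N_0}g^2,\qquad|\log\ld(U)+ga_0\E W|\le C_Mg^2.
\]
\end{corollary}

\begin{proof}
Sum the last bound of Proposition~\ref{PROP:2} over the depth. For the second inequality, take $N_0=1$ and expand $\ld(U^1)=\E e^{-g(a_0W+b_0\psi)}$, using Lemma~\ref{LEM:W} and $W\ge0$.
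\end{proof}

\subsection{Partition functions and tightness}\label{SUBSEC:tight}

We now allow any $g>0$, and constants may depend on $g$ and $M$. Put $g_k=gM^{-k\kk}$. The $k$-th descendant of a model $U$ has coupling $g_k$ and regularization parameter $\eps M^{kH}$. We write $\ld_k$ for its ratio $\ld$ in \eqref{rec}. Its copies on an interval $J\in\D_k$ are denoted by $\om_J$, $z_J$, $m_J$, and so on.

Let $n$ be so large that, with $L=M^n$,
\begin{equation}\label{n}
g_n\le g_*,\qquad2P(L)\le g_n^{-\alpha},\qquad L(2A_0g_n^{1-\alpha})^{g_n^{-\alpha}}\le\tfrac12,\qquad\sum_{k\ge n}g_k^\alpha\le\tfrac14.
\end{equation}
These conditions hold for all large $n$, since $\beta<\alpha\kk$. Let $\G_n$ be the $\sigma$-algebra $\G$ of Subsection~\ref{SUBSEC:pulse} for $L$ blocks. For a model of depth $N\ge n$, put
\[
\Phi=\E\Big[e^{-U^n}\prod_{J\in\D_n}\om_J\,\Big|\,\G_n\Big].
\]
Then $\Phi/\E\Phi$ is the density of $\om\,d\PP$ on $\G_n$, and
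\begin{equation}\label{logZ}
\log\E e^{-U}=\log\E\Phi+\sum_{k=n}^{N-1}M^k\log\ld_k.
\end{equation}

\begin{lemma}\label{LEM:top}
We have $\|\Phi\|_2\le C_n$ and $\E\Phi\ge c_n>0$, uniformly over all models with coupling $g$ and depth at least $n$.
\end{lemma}

\begin{proof}
Apply Lemmas~\ref{LEM:dec} and~\ref{LEM:cor} with $L$ blocks. By \eqref{n} and Proposition~\ref{PROP:1},
\begin{equation}\label{topprod}
\Big\|\prod_{J\in\D_n}F_J\Big\|_2\le C_n\qquad\text{if each }F_J\in\{1,\ z_J,\ \|m_J\|_{L^2}\}.
\end{equation}
Since $U^n\ge-C_n$, the upper bound follows.

Chebyshev's inequality with exponent $g_n^{-\alpha}$ and \eqref{n} give $\PP(\min_Jz_J<\frac12)\le\frac12$. Hence the measure $\prod_J\om_J\,d\PP$ has total mass between $2^{-L-1}$ and $C_n$. Moreover, $U^n\le gV^n_\eps+C_n$, and
\[
\E\Big[V^n_\eps\prod_J\om_J\Big]\le\sum_{J\ne J'}\E\Big[\|m_J\|_{L^2}\|m_{J'}\|_{L^2}\prod_{J''\ne J,J'}z_{J''}\Big]\le C_n.
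\]
Jensen's inequality under this measure gives the lower bound.
\end{proof}

Let $\rho^N_\eps=\om\,d\PP$ for the model $U=gV^N_\eps$. We use the same symbol for the law of $X$ under this measure. For fixed $\eps$, it converges to $\rho_\eps$ in total variation as $N\to\infty$.

\begin{lemma}\label{LEM:tight}
Let $J\in\D_k$, and let $F\ge0$ be a function of the increment of $X$ over $J$. Then $\E_{\rho_\eps}F\le C\|F\|_4$, uniformly in $\eps$, $k$, and $J$.
\end{lemma}

\begin{proof}
It suffices to prove the bound for $\rho_\eps^N$, uniformly in $N\ge n$. If $k\le n$, then $F$ is $\G_n$-measurable, and Lemma~\ref{LEM:top} applies.

Otherwise, let $J^i\in\D_i$ be the interval containing $J$, for $n\le i\le k$. Put $f^i=\E[F\om_{J^i}|\F_{J^i}]$, so that $f^k=Fz_J$. Dropping the factor $e^{-gW}$ in \eqref{rec} gives
\[
f^{i-1}\le\ld_{i-1}^{-1}\,\E\Big[f^i\prod_{J'}z_{J'}\,\Big|\,\F_{J^{i-1}}\Big],
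\]
where $J'$ runs over the other subintervals of $J^{i-1}$ in $\D_i$. Define $p_i$ by $\frac1{p_i}=\frac14+\sum_{l=i}^kg_l^\alpha$. By H\"older's inequality and \eqref{prod} with $p=g_{i-1}^{-\alpha}$,
\[
\|f^k\|_{p_k}\le2\|F\|_4,\qquad\|f^{i-1}\|_{p_{i-1}}\le(1+Cg_{i-1}^{1-\alpha})\|f^i\|_{p_i}.
\]
Since $p_n\ge2$, we obtain $\|f^n\|_2\le C\|F\|_4$. Finally, Lemma~\ref{LEM:top} and \eqref{topprod} give
\[
\E_{\rho_\eps^N}F\le C\,\E\Big[f^n\prod_{J'\in\D_n,\ J'\ne J^n}z_{J'}\Big]\le C\|f^n\|_2.\qedhere
\]
\end{proof}

In particular, the $r$-th moment of the increment over an $M$-adic interval $J$ is at most $C_r|J|^{Hr}$ under $\rho_\eps$. Kolmogorov's chaining argument on the $M$-adic grid bounds the moments of every H\"older norm of order less than $H$, uniformly in $\eps$. Hence $\{\rho_\eps\}$ is tight, and every limit point has the regularity stated in Theorem~\ref{THM:main}.

\subsection{Uniqueness of the limiting measure}

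Fix $n$ satisfying \eqref{n}, and let $N\ge n$. Let $\Phi^N_\eps$ be the function $\Phi$ for the model $gV^N_\eps$. We compare the depths $N+1$ and $N$ by changing the weights $\om_J$, $J\in\D_n$, one at a time.

When the other blocks are frozen, $e^{-gV^n_\eps}$ is a number in $[0,1]$ times $e^{-\ip{\Gamma_J}{\ell_J}}$, where $\Gamma_J=g\,\delta_\eps*(\ell-\ell_J)\in C_b^+$. Thus \eqref{maj2} gives
\[
|\Phi_\eps^{N+1}-\Phi_\eps^N|\le\sum_{J\in\D_n}\Big(|\hat z_J|\prod_{J'\ne J}z_{J'}+g\|\hat m_J\|_{L^2}\sum_{J'\ne J}\|m_{J'}\|_{L^2}\prod_{J''\ne J,J'}z_{J''}\Big).
\]
Here each factor $z$ or $m$ belongs to one of the two models. By Lemma~\ref{LEM:dec} and Propositions~\ref{PROP:1} and~\ref{PROP:2}, the right-hand side has $L^2(\Omega)$ norm at most $C_n2^{-N}$.

The positions of $X$ at the times $jM^{-n}$ are $\G_n$-measurable. By Lemma~\ref{LEM:top}, their joint laws under $\rho^N_\eps$ and $\rho_\eps$ therefore differ by at most $C_n2^{-N}$ in total variation, uniformly in $\eps$.

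For fixed $N$, the measures $\rho_\eps^N$ converge in total variation as $\eps\to0$, by Lemma~\ref{LEM:W} and $V^N_\eps\ge0$. Hence the joint law of these positions under $\rho_\eps$ converges as $\eps\to0$. Since $n$ can be arbitrarily large, all limit points of $\rho_\eps$ coincide. This proves that $\rho_\eps$ converges weakly to a measure $\rho$.

\subsection{Equivalence and singularity}\label{SUBSEC:sing}

Fix $n$ satisfying \eqref{n}.

\begin{proof}[Proof of Theorem~\ref{THM:main}\,\textup{(i)(a)}]
Let $\kk>\frac12$ and $U=gV_\eps^N$. By scaling, Corollary~\ref{COR:ld} gives
\[
\Big|M^k\log\ld_k+g\sum_{J\in\D_k}\E W_J\Big|\le CM^kg_k^2=Cg^2M^{k(1-2\kk)},\qquad n\le k<N.
\]
The right-hand side is summable. By \eqref{logZ} and Lemmas~\ref{LEM:W} and~\ref{LEM:top},
\[
|\log\E e^{-gV_\eps^N}+g\E V_\eps^N|\le C.
\]
Letting $N\to\infty$ proves \eqref{unif}. The same bound with $2g$ shows that $e^{-g(V_\eps-\E V_\eps)}$ is bounded in $L^2(\mu)$. It therefore converges in $L^1(\mu)$ to $e^{-g\overline V}$.
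\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:main}\,\textup{(i)(b)}]
Let $\kk\le\frac12$. For $l>n$, define
\[
S_l=g\sum_{k=n}^{l-1}\sum_{J\in\D_k}|J|^\kk\psi_J,\qquad\Sigma_l=\sum_{k=n}^{l-1}M^kg_k^2.
\]
Then $S_l$ is bounded and continuous, and $\Sigma_l\to\infty$. We show that $S_l/\Sigma_l$ separates $\mu$ from $\rho$.

\smallskip\noindent$\bullet$ {\bf Step 1: The Gaussian measure.}
For $0<b\le1$, consider the model $bS_l$. Its $k$-th descendant is a model with coupling $bg_k$ and with all coefficients $a$ equal to zero. By \eqref{logZ}, Lemma~\ref{LEM:top}, and Corollary~\ref{COR:ld},
\[
\log\E_\mu e^{-bS_l}\le C+Cb^2\Sigma_l.
\]
Choosing $b$ small, we obtain
\begin{equation}\label{muS}
\mu(S_l<-c\Sigma_l)\to0\qquad\text{for every }c>0.
\end{equation}

\smallskip\noindent$\bullet$ {\bf Step 2: Two covariance bounds.}
Let $\eta$ be a standard Gaussian linear functional of $X^{(1)}$, and let $\Delta=X_t-X_s$. A Gaussian integration gives
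\[
\Cov\big(\cos\eta,\delta_\eps(\Delta)\big)=e^{-\frac12}\,\E[\delta_\eps(\Delta)]\Big(\exp\frac{\Cov(\eta,\Delta^{(1)})^2}{2(|t-s|^{2H}+\eps^2)}-1\Big)\ge0.
\]
Thus $\Cov(\psi_J,W_{J'})\ge0$ for all $J,J'$. Since $\Cov(X^{(1)}_1,\Delta^{(1)})>0$ for $s<t$, there is $c_0>0$ with $\Cov(\psi,W)\ge c_0$ for all $\eps\le1$.

For $1\le N_1\le N_0$, put $T=\sum_{k<N_1}\sum_{J\in\D_k}|J|^\kk\psi_J$ and $V=V_\eps^{N_0}$. Let $T_j$ and $V_j$ be the sums of their terms with $J\subset I_j$. For $\eps\le1$, we claim that
\begin{equation}\label{cov}
\Cov(V,T)-\sum_j\Cov(V_j,T_j)\ge c_0,\qquad
\Var T-\sum_j\Var T_j\le C_2,
\end{equation}
where $C_2\ge c_0$ does not depend on $N_0$ or $N_1$. The first inequality follows from the positivity just proved. For the second, Corollary~\ref{COR:ld} gives $\log\ld(\gamma T)\le C\gamma^2$ for small $\gamma>0$. Divide by $\gamma^2$ and let $\gamma\to0$.

\smallskip\noindent$\bullet$ {\bf Step 3: The polymer measure.}
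Set $b=c_0/C_2$. Let $N_0$ be a large integer, and let $N\ge l+N_0$ and $\eps\le M^{-lH}$. Write $\ld_k(b)$ and $\ld_k(0)$ for the ratios belonging to the models $gV_\eps^N-bS_l$ and $gV^N_\eps$. They agree for $k\ge l$.

Fix $n\le k<l$, and truncate the $k$-th descendants to depth $N_0$. By Corollary~\ref{COR:ld}, this changes $\log\ld_k(b)$ and $\log\ld_k(0)$ by at most $C2^{-N_0}g_k^2$. The truncated descendant of $gV_\eps^N-bS_l$ is $g_k(V-bT)$ as in Step 2, with $N_1=\min(N_0,l-k)$ and with regularization parameter at most one.

For fixed $N_0$, the variables $V-bT$ are uniformly bounded from below. Their squares are uniformly integrable by Lemma~\ref{LEM:W}. Hence, as $k\to\infty$,
\[
\log\ld\big(g_k(V-bT)\big)=-g_k\E W+\frac{g_k^2}2\Big(\Var(V-bT)-\sum_j\Var(V_j-bT_j)\Big)+o(g_k^2),
\]
uniformly in $l$ and $\eps$. The same expansion holds with $b=0$. Subtracting and using \eqref{cov}, we obtain
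\[
\log\ld_k(b)-\log\ld_k(0)\le\Big(-bc_0+\frac{b^2C_2}2+C2^{-N_0}+o(1)\Big)g_k^2\le-\frac{bc_0}4g_k^2,
\]
provided that first $N_0$ and then $k$ are large enough.

The finitely many remaining values of $k$ contribute a bounded amount to \eqref{logZ}. Therefore
\[
\log\E_{\rho^N_\eps}e^{bS_l}\le C-\tfrac14bc_0\Sigma_l,
\]
with $C$ independent of $l$. Letting $N\to\infty$ and then $\eps\to0$ gives the same bound for $\rho$. Hence $\rho(S_l<-c_0\Sigma_l/8)\to1$. Together with \eqref{muS}, this proves that $\rho$ and $\mu$ are mutually singular.
\end{proof}

\subsection{Proof of Proposition~\ref{PROP:1}}\label{SUBSEC:pf1}

We argue by induction on the depth. For the zero model, $z=\ld=1$ and Lemma~\ref{LEM:gauss} applies. Suppose that the bounds hold for the child, so that \eqref{prod} is available. Let $2\le p\le g^{-\alpha}$. We write $z^{(j)}=\prod_{i\ne j}z_i$, and we omit two indices in the same way in $z^{(ij)}$. Note that $|\chi-1|\le4g$ for small $g$.

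The constants are chosen in the following order: $A_1$, then $M$, then $A_0$ and $A_2$, and finally $g_*$.

\smallskip\noindent$\bullet$ {\bf Step 1: The function $z$.}
The blocks are conditionally independent given $\G$. By \eqref{rec},
\[
\ld z=\chi\,\E\Big[\prod_jz_j-\mathcal E\,\Big|\,\F\Big],\qquad
\mathcal E=\E\Big[(1-e^{-ga_0W})\prod_j\om_j\,\Big|\,\G\Big].
\]
Since $W=\sum_{i<j}\ip{\delta_\eps*\ell_i}{\ell_j}\ge0$, we have
\[
0\le\mathcal E\le g\sum_{i<j}\|m_i\|_{L^2}\|m_j\|_{L^2}z^{(ij)}.
\]
Thus $\|\mathcal E\|_p\le gM^2A_1^2$ by \eqref{prod}.

Put $w_j=z_j-1$. Expanding the product and applying Lemma~\ref{LEM:dec} to each term gives
\[
\Big\|\prod_jz_j-1-\sum_jw_j\Big\|_p\le(MA_0gp)^2.
\]
Consequently,
\[
\ld z=1+\sum_j\E[w_j|\F]+\mathcal R,\qquad\|\mathcal R\|_p\le(8+2M^2A_1^2)g+(MA_0gp)^2.
\]
Taking expectations, we find $\ld-1=\E\mathcal R$. The case $p=2$ gives $|\ld-1|\le C_Mg$. We may thus assume that $\ld\ge\frac12$ and $\chi/\ld\le2$.

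Each $w_j$ is an even function of $B_j$ with mean zero. By Lemmas~\ref{LEM:even} and~\ref{LEM:cor},
\[
\sum_j\|\E[w_j|\F]\|_p\le2PA_0g'p.
\]
Choose $A_0=32+8M^2A_1^2$. Since $\ld(z-1)=\sum_j\E[w_j|\F]+\mathcal R-\E\mathcal R$, we obtain
\[
\|z-1\|_p\le\Big(4PM^{-\kk}+\frac12+4M^2A_0g^{1-\alpha}\Big)A_0gp\le A_0gp
\]
by \eqref{M}, if $g_*$ is small.

\smallskip\noindent$\bullet$ {\bf Step 2: The densities.}
Dropping the factor $e^{-ga_0W}$ in \eqref{rec}, we have
\[
m\le2\sum_j\E[m_jz^{(j)}|\F].
\]
The $L^1$ norm of the child's density at $B_j$ is $z_j$. Hence Lemma~\ref{LEM:avg} and \eqref{prod} give
\[
\||m|_*\|_p\le C+16\tau^{\frac\kk2}A_1.
\]
This is at most $A_1$ if $A_1\ge2C$ and \eqref{M} holds. In particular, $A_1$ does not depend on $M$.

In the same way, with Minkowski's inequality in the second variable,
\[
q^\flat\le2\sum_j\E[(q_j)^\flat z^{(j)}|\F]+2\sum_{i\ne j}\E\big[m_i\|m_j\|_{L^2}z^{(ij)}\,\big|\,\F\big].
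\]
Recall that $(q_j)^\flat$ carries an extra factor $\tau^{\kk/2}$. Therefore
\[
\||q^\flat|_*\|_p\le C\tau^{\frac\kk2}A_2+C_M\le A_2
\]
for large $A_2$. This closes the induction. \qed

\subsection{Proof of Proposition~\ref{PROP:2}}\label{SUBSEC:pf2}

We construct $\hat m$ and $\hat q$ by induction on $N$. Their sizes are measured by
\[
D_0=\sup_p\frac{\|\hat z\|_p}p,\qquad D_1=\sup_p\frac{\||\hat m|_*\|_p}p,\qquad D_2=\sup_p\frac{\||\hat q^\flat|_*\|_p}p,
\]
where $2\le p\le g^{-\alpha}$. Let $D_i'$ denote the corresponding quantities for the children, with $g'$ in place of $g$.

\smallskip\noindent$\bullet$ {\bf Step 1: The case $N=0$.}
Here $\tilde\om=1$, and \eqref{rec} gives $|\om-1|\le C_Mg(1+W)$. Thus \eqref{maj} holds with $\hat q=0$ and $\hat m=C_Mg\,\E_h[(1+W)\ell]$.

Conditionally on $\G$, the density of the mean of $\ip{\delta_\eps*\ell_i}{\ell_j}\ell_k$ is at most
\[
\|m_i^0\|_{L^2}\|m_j^0\|_{L^2}\,m_k^0\quad\text{if }k\notin\{i,j\},
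\qquad
\|m_j^0\|_{L^2}\,(q_i^0)^\flat\quad\text{if }k=i,
\]
and symmetrically if $k=j$. By Lemma~\ref{LEM:gauss}, $D_0+D_1+D_2\le C_Mg$.

\smallskip\noindent$\bullet$ {\bf Step 2: The difference of the partition functions.}
Let $N\ge1$. The two models have the same $a_0$ and $b_0$, and their children satisfy the induction hypothesis. By \eqref{rec},
\begin{equation}\label{tele}
\ld\om-\tilde\ld\tilde\om=\chi e^{-ga_0W}\sum_j\Omega_j(\om_j-\tilde\om_j),\qquad\Omega_j=\prod_{i<j}\tilde\om_i\prod_{i>j}\om_i.
\end{equation}
In the $j$-th term, $z_i,m_i,q_i$ will refer to whichever model appears in $\Omega_j$. Proposition~\ref{PROP:1} and \eqref{prod} apply to either choice. We also write
\[
ga_0W=ga_0W^{(j)}+\ip{\Gamma_j}{\ell_j},\qquad\Gamma_j=ga_0\,\delta_\eps*(\ell-\ell_j)\in C_b^+,
\]
where $W^{(j)}\ge0$ does not involve the block $I_j$.

Let $\mathcal T_j$ be the conditional expectation, given $\G$, of the $j$-th term of \eqref{tele}. Integrate first over $Y^{I_j}$, using \eqref{maj2} for the child, and then over the other blocks. This gives
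\begin{align*}
|\mathcal T_j-\hat z_j|\le{}&|\hat z_j|\Big(4gz^{(j)}+|z^{(j)}-1|+2g\sum_{\substack{i<k\\ i,k\ne j}}\|m_i\|_{L^2}\|m_k\|_{L^2}z^{(ijk)}\Big)\\
&+2g\|\hat m_j\|_{L^2}\sum_{i\ne j}\|m_i\|_{L^2}z^{(ij)}.
\end{align*}
Expand $z^{(j)}-1$ in the variables $z_i-1$ and apply Lemma~\ref{LEM:dec}. We find
\[
\ld z-\tilde\ld\tilde z=\sum_j\E[\hat z_j|\F]+\mathcal R,\qquad\|\mathcal R\|_p\le C_Mgp\,(pD_0'+D_1').
\]
Since $\E\hat z_j=0$, the case $p=2$ gives
\begin{equation}\label{dld}
|\ld-\tilde\ld|\le C_Mg(D_0'+D_1').
\end{equation}
The functions $\hat z_j$ are even, and $\ld\hat z=(\ld z-\tilde\ld\tilde z)+(\tilde\ld-\ld)\tilde z$. By Lemmas~\ref{LEM:even} and~\ref{LEM:cor},
\begin{equation}\label{D0}
D_0\le4PD_0'+C_Mg^{1-\alpha}(D_0'+D_1').
\end{equation}

\smallskip\noindent$\bullet$ {\bf Step 3: Construction of $\hat m$ and $\hat q$.}
Fix $\Ld,\Ld'\in C_b^+$. Freeze all the noise except $Y^{I_j}$, and put $x=\ip\Ld{\ell-\ell_j}\ge0$. Up to a frozen factor in $[0,1]$, the product $e^{-ga_0W}e^{-\ip{\Ld'}\ell}(1-e^{-\ip\Ld\ell})$ equals
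\[
e^{-\ip{\Ld'+\Gamma_j}{\ell_j}}\Big(e^{-x}\big(1-e^{-\ip\Ld{\ell_j}}\big)+(1-e^{-x})\Big).
\]
By \eqref{maj} and \eqref{maj2} for the child, its integral against $\om_j-\tilde\om_j$ is at most
\[
\ip\Ld{\hat m_j}+\ip{\Ld\otimes(\Ld'+\Gamma_j)}{\hat q_j}+\ip\Ld{\ell-\ell_j}\big(|\hat z_j|+\ip{\Ld'+\Gamma_j}{\hat m_j}\big)
\]
in absolute value. In view of \eqref{tele}, the inequality \eqref{maj} therefore holds with
\begin{align*}
\hat m&=2|\ld-\tilde\ld|\,\tilde m+2\sum_j\E_h\Big[\Omega_j\Big(\hat m_j+\int\hat q_j(\cdot,y)\Gamma_j(y)\,dy+(\ell-\ell_j)\big(|\hat z_j|+\ip{\Gamma_j}{\hat m_j}\big)\Big)\Big],\\
\hat q&=2\sum_j\E_h\Big[\Omega_j\big(\hat q_j+(\ell-\ell_j)\otimes\hat m_j\big)\Big].
\end{align*}

Condition on $\G$. The four terms inside the expectation in $\hat m$ are then bounded, in order, by
\begin{gather*}
\hat m_jz^{(j)},\qquad
g\,(\hat q_j)^\flat\sum_{i\ne j}\|m_i\|_{L^2}z^{(ij)},\qquad
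|\hat z_j|\sum_{i\ne j}m_iz^{(ij)},\\
g\|\hat m_j\|_{L^2}\sum_{i\ne j}\Big((q_i)^\flat z^{(ij)}+m_i\sum_{k\ne i,j}\|m_k\|_{L^2}z^{(ijk)}\Big).
\end{gather*}
For the first term, we use Lemma~\ref{LEM:avg} and \eqref{prod}. For the other three, Minkowski's inequality, \eqref{prod}, and Proposition~\ref{PROP:1} suffice. Together with \eqref{dld}, this gives
\begin{equation}\label{D1}
D_1\le CPD_1'+C_MD_0'+C_Mg(D_1'+D_2').
\end{equation}
Similarly, the two terms in $\hat q$ contribute $(\hat q_j)^\flat z^{(j)}$ and $\|\hat m_j\|_{L^2}\sum_{i\ne j}m_iz^{(ij)}$ to $\hat q^\flat$. Hence
\begin{equation}\label{D2}
D_2\le CPD_2'+C_MD_1'.
\end{equation}

\smallskip\noindent$\bullet$ {\bf Step 4: Contraction.}
Let $\bar C\ge1$ be the largest of the constants $C_M$ in \eqref{D0}, \eqref{D1}, and \eqref{D2}. Put
\[
D=D_0+\bar C^{-1}D_1+\bar C^{-2}D_2,
\]
and define $D'$ in the same way. By \eqref{M}, for small $g_*$,
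\[
D\le\big(CP+1+C_Mg^{1-\alpha}\big)D'\le\tfrac12M^\kk D'.
\]
The coupling of the child is $gM^{-\kk}$. Starting from Step 1, induction therefore gives $D\le C_M2^{-N}g$. The bound on $|\ld-\tilde\ld|$ now follows from \eqref{dld}. \qed

\section{Non-convergence at and above the Flory exponent}

It remains to prove Theorem~\ref{THM:main}\,(ii). Assume that $H>\frac12$ and $\gamma:=H(d+2)-3\ge0$. Then $Hd>1$.

Put $\nu=H+\frac12>1$. We use two facts about the Cameron-Martin space $\HH$ of $\mu$. It embeds continuously into the Sobolev space $H^\nu(0,1)$, and it contains all smooth paths that start at the origin. Both follow from the spectral representation of $X$, whose kernel is a multiple of $(e^{ity}-1)|y|^{-\nu}$.

In this section, we set
\[
\tau=\eps^{\frac1H},\qquad\vartheta=\tau^{-\frac\gamma3},\qquad v=\vartheta\tau^{H-1}.
\]
Then $v\to\infty$ as $\eps\to0$, and $\vartheta v^2=\tau^{1-Hd}$. Define
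\[
\Psi(y)=(2\pi)^{-\frac d2}\int_0^\infty(1+r^{2H})^{-\frac d2}\exp\Big(-\frac{y^2r^2}{2(1+r^{2H})}\Big)dr.
\]
Finally, let $E_*=g\Psi(0)$ if $\gamma=0$, and $E_*=\infty$ if $\gamma>0$.

\begin{proposition}\label{PROP:non}
For every $K>0$,
\[
\limsup_{\eps\to0}\frac{-\log Z_\eps}{v^2}<E_*\le\liminf_{\eps\to0}\frac{-\log\E\big[e^{-gV_\eps}\ind_{\{\|X\|_{L^2}\le K\}}\big]}{v^2}.
\]
\end{proposition}

The proposition implies that $\rho_\eps(\|X\|_{L^2}\le K)\le e^{-cv^2}$ for small $\eps$. This proves Theorem~\ref{THM:main}\,(ii).

\begin{proof}
$\bullet$ {\bf Step 1: A straight drift.}
Fix $y>0$ and a unit vector $\mathbf e$. In Lemma~\ref{LEM:BD}, choose the constant drift equal to the path $k_t=yvt\,\mathbf e$. The increment of $X+k$ over a time $u$ is Gaussian, with mean $yvu\,\mathbf e$ and variance $u^{2H}$ in each coordinate. Substituting $u=\tau r$ gives $\E V_\eps(X+k)\le\tau^{1-Hd}\Psi(y\vartheta)$. Hence
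\begin{equation}\label{line}
-\log Z_\eps\le v^2\big(g\vartheta\Psi(y\vartheta)+Cy^2\big).
\end{equation}

If $\gamma>0$, take $y=1$. Since $\Psi(\vartheta)\le C/\vartheta$ for $\vartheta\ge1$, the bracket in \eqref{line} is bounded.

If $\gamma=0$, then $\vartheta=1$. By Fatou's lemma,
\[
\liminf_{y\to0}\frac{\Psi(0)-\Psi(y)}{y^2}\ge c\int_0^\infty r^2(1+r^{2H})^{-\frac d2-1}dr=\infty.
\]
Thus the bracket is less than $g\Psi(0)$ for small $y$. This proves the first inequality in both cases.

\smallskip\noindent$\bullet$ {\bf Step 2: The tamed partition function.}
Fix $L\ge1$ and put $T=L\tau/\vartheta$. Then $T\eps^{-d}=Lv^2$ and $T/\eps=L/v$. Let $V_{\eps,T}$ be the part of $V_\eps$ with $t-s<T$, so that $0\le V_{\eps,T}\le Lv^2$. Define the bounded functional
\[
F(h)=gV_{\eps,T}(h)+gLv^2\,\ind_{\{\|h\|_{L^2}>K\}}.
\]
It satisfies $e^{-gV_\eps}\ind_{\{\|X\|_{L^2}\le K\}}\le e^{-F(X)}$.

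We claim that, on the event $\{\|X\|_{L^2}\le\log v\}$, every $k\in\HH$ satisfies
\begin{equation}\label{path}
F(X+k)+\tfrac12\|k\|_\HH^2\ge gV_{\eps,T}(X)-o(v^2),
\end{equation}
with a deterministic error that does not depend on $k$. This is clear if $\|X+k\|_{L^2}>K$ or $\|k\|_\HH^2>2gLv^2$. Otherwise, $\|k\|_{L^2}\le K+\log v$, and interpolation gives
\[
\|k'\|_{L^2}\le C\|k\|_{L^2}^{1-\frac1\nu}\|k\|_{H^\nu}^{\frac1\nu}=o(v).
\]
Since $\|\nabla\delta_\eps\|_{L^\infty}\le C\eps^{-d-1}$, it follows that
\[
|V_{\eps,T}(X+k)-V_{\eps,T}(X)|\le C\eps^{-d-1}T^2\|k'\|_{L^2}=CL^2v\|k'\|_{L^2}=o(v^2).
\]
This proves \eqref{path}.

Apply \eqref{path} with $k=I(\theta)$ in Lemma~\ref{LEM:BD}, and note that $\|I(\theta)\|_\HH^2\le\int_0^1\|\theta(s)\|_\HH^2ds$. The event above has probability tending to one, $F\ge0$, and $V_{\eps,T}\le Lv^2$. Therefore
\[
-\log\E e^{-F(X)}\ge g\,\E V_{\eps,T}(X)-o(v^2)
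=v^2\Big(g(2\pi)^{-\frac d2}\,\vartheta\int_0^{L/\vartheta}(1+r^{2H})^{-\frac d2}dr-o(1)\Big).
\]
If $\gamma>0$, the bracket tends to $g(2\pi)^{-d/2}L$ as $\eps\to0$. If $\gamma=0$, it tends to a number that increases to $g\Psi(0)$ with $L$. Letting $L\to\infty$ proves the second inequality.
\end{proof}

\end{document}
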